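\documentclass[11pt]{amsart}
\usepackage{amsmath,amssymb}
\newcommand{\R}{\mathbb R}\newcommand{\Z}{\mathbb Z}\newcommand{\C}{\mathbb C}
\newcommand{\eps}{\varepsilon}\newcommand{\ph}{\varphi}
\newcommand{\X}{\mathcal X}\newcommand{\G}{\mathcal G}\newcommand{\B}{\mathcal B}
\newcommand{\Q}{\mathcal Q}\newcommand{\E}{\mathcal E}\newcommand{\K}{\mathcal K}
\newcommand{\av}[1]{\langle#1\rangle}
\newcommand{\tn}[1]{|\!|\!|#1|\!|\!|}
\DeclareMathOperator{\dist}{dist}\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\ad}{ad}\DeclareMathOperator{\im}{Im}
\newtheorem{theorem}{Theorem}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{definition}{Definition}

\begin{document}

\title{Stability for all times of the nonlinear modes of a beam equation}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We study the nonlinear modes of the Woinowsky-Krieger beam equation, that is, its periodic solutions with one Fourier component. We take a mode of arbitrary amplitude and give each of the infinitely many other modes a random energy of order $T$. The load is below the buckling load of the mode and outside a countable set. For almost every amplitude we prove a dichotomy. If the mode is linearly stable with respect to every other mode, then with probability tending to one as $T\to0$ the solution is almost periodic and stays close to the mode for all times. Otherwise it almost surely does not stay close. The twist condition needed in the proof is verified, not assumed.
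\end{abstract}

\section{Introduction}

The model proposed in 1950 by Woinowsky-Krieger \cite{WK} describes a hinged beam whose tension grows with its elongation. In normalized form it reads
\begin{equation}\label{beam}
\begin{cases}
u_{tt}+u_{xxxx}+\big[P-\frac2\pi\|u_x\|_{L^2(0,\pi)}^2\big]u_{xx}=0,&x\in(0,\pi),\\
u=u_{xx}=0,&x\in\{0,\pi\},
\end{cases}
\end{equation}
where $P$ is the axial load. It has periodic solutions $\Theta_m(t)\sin mx$ of every amplitude, called nonlinear modes. Battisti, Berchio, Ferrero and Gazzola \cite{BBFG} asked when such a mode passes its energy to another one. Building on Cazenave and Weissler \cite{CW}, they studied the linear stability of one mode with respect to a second; see also \cite{GaGa}. They argued that this linear notion is adequate in nonlinear regimes as well.

For two modes the claim can be tested by classical KAM theory, as Ghisi and Gobbino \cite{GG} did for the Kirchhoff string. A real disturbance, however, excites all the modes. Three or more modes can then be in resonance, and no test on pairs detects this. The question is whether linear stability still says anything about \eqref{beam} on an infinite time interval.

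We prove that it decides the outcome, in a probabilistic sense, for almost every amplitude (Theorem \ref{main}). The disturbance is thermal: all the other modes receive the same mean energy $T$. Its total energy is infinite, so conservation of energy gives no protection. In the stable case the solution nevertheless moves on an invariant torus with probability close to one.

Tori of full dimension were built by Bourgain \cite{Bo} for Schr\"odinger equations with external parameters, with rapidly decaying actions. Sparse tori of finite regularity were obtained in \cite{BMP}, and equations without parameters were treated in \cite{BGR,BP}. See \cite{TL} for the problem of polynomial decay and \cite{DFP} for weakly interacting particles. For thermal data of Schr\"odinger equations, near conservation of the actions over long finite times was proved in \cite{BMT}. Here the reference motion is large, there are no external parameters, the actions decay only like $n^{-2}$, and the tori must carry most of a prescribed measure. We know of no earlier result with these features.

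The proof has three parts. First, the twist of the mode is an infinite determinant with possible singularities at a dense set of amplitudes. We show that it is almost everywhere nonzero by viewing it as the boundary value of a meromorphic function. The use of complex parameters goes back to Kolmogorov; see \cite{He}. Second, we remove the strong interactions of the high modes, from the top down; compare the normal form of \cite{BH}. Third, we run Arnold's iteration \cite{Ar} while the random actions are revealed with increasing precision, as in stochastic localization \cite{El}. Fourier coefficients are measured in $\ell^p$ with $p<1/2$. If the action domain shrinks by a factor $L$, the relative size of a resonant term grows by $L^2$, but the term remains resonant only with probability about $1/L$. Its $p$-th moment thus decreases. The exponent $1/2$ is that of Chirikov's overlap criterion \cite{Ch}, and fractional moments are borrowed from localization theory \cite{AM}.

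\section{Nonlinear modes}

Write $u=\sum q_n(t)\sin nx$ and $\lambda_n^2=n^2(n^2-P)$. Then \eqref{beam} is the Hamiltonian system with energy
\[
H=\frac12\sum_n(\dot q_n^2+\lambda_n^2q_n^2)+\frac14\Big(\sum_nn^2q_n^2\Big)^2 .
\]
The phase space is $\X=H^1_0\times H^{-1}$, with squared norm $\sum(n^2q_n^2+n^{-2}\dot q_n^2)$. The nonlinearity is a polynomial map from $H^1_0$ to $H^{-1}$. Hence the Cauchy problem is locally well posed in $\X$, and solutions exist as long as they are bounded. A mode that vanishes initially, together with its velocity, vanishes forever.

Fix $m\ge1$ and $P<m^2$. If only $q_m$ is present, it solves a Duffing equation. Its solution $\Theta_m$ of energy $E>0$ is periodic, and we denote the orbit by $\mathcal O_E\subset\X$.

We use canonical coordinates $(I,\ph_0)$ for this oscillator. Here $\ph_0\in\R/4\pi\Z$ is twice the usual angle, measured from a turning point, and $I$ is half the usual action. Let $h(I)$ be the energy, $\omega=h'(I)$, and $\Xi(I,\ph_0)=m^2q_m^2$. The function $\Xi$ is even and $2\pi$-periodic in $\ph_0$. Both $h$ and $\Xi$ are analytic for $I\ge0$, the point $I=0$ included. With $e_n=n^2/\lambda_n$,
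\begin{equation}\label{small}
\omega=2\lambda_m+3e_m^2I+O(I^2),\qquad\Xi=2e_mI(1+\cos\ph_0)+O(I^2).
\end{equation}
The period formula in \cite[Theorem 1]{BBFG} gives $\omega'>0$ for $I>0$.

\section{Stability of the nonlinear modes}

\begin{definition}[\cite{BBFG}]
The mode $\Theta_m$ is linearly stable with respect to the mode $n\ne m$ if all solutions of
\begin{equation}\label{hill}
\ddot\xi+\big(\lambda_n^2+n^2\Xi(I,\omega t)\big)\xi=0
\end{equation}
are bounded.
\end{definition}

We measure the size of the $n$-th mode by $\E_n=\frac12(\dot q_n^2+n^4q_n^2)$.

\begin{definition}
Let $0<T<E$ and $m\le M\le\infty$. The thermal perturbation $\mathbb P_{T,M}$ of $\mathcal O_E$ is the law of the following independent initial data. The $m$-th mode has uniform phase and energy uniform in $[E-T,E+T]$. For $n\le M$, $n\ne m$, the numbers $n^2q_n$ and $\dot q_n$ are centered Gaussians of variance $T$. The modes $n>M$ vanish.
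\end{definition}

These data belong to $\X$ almost surely, and they are smooth if $M<\infty$. Each perturbing $\E_n$ has mean $T$.

\begin{theorem}\label{main}
Let $m\ge1$. There is a countable set of loads, disjoint from $[0,\frac12]$, such that for every other $P<m^2$ and almost every $E>0$ the following holds, with constants $M_0,C,r>0$ depending on $m,P,E$.
\begin{itemize}
\item[(i)] Assume that $\Theta_m$ is linearly stable with respect to every $n\ne m$. Then, with $\mathbb P_{T,M}$-probability tending to $1$ as $T\to0$, uniformly for $M_0\le M\le\infty$, the solution of \eqref{beam} is global and almost periodic in $\X$, and
\begin{equation}\label{concl}
\begin{gathered}
\sup_{t\in\R}\dist_\X\big((u,u_t)(t),\mathcal O_E\big)\le T^{1/3},\\
\sup_{t\in\R}\E_n(t)\le C\E_n(0)+T^{1+\alpha}n^{-\alpha}\qquad\forall n\ne m,
\end{gathered}
\end{equation}
where $\alpha=10^{-3}$.
\item[(ii)] Otherwise, for all $T$ and all $M\ge M_0$, the probability that the solution stays within distance $r$ of $\mathcal O_E$ for all $t\in\R$ is zero.
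\end{itemize}
\end{theorem}

No smallness of $E$ is assumed. Statement (i) involves infinitely many stability conditions, and the next result shows that they are compatible.

\begin{theorem}\label{density}
Let $m\ge1$ and $P<1$. The set of energies at which $\Theta_m$ is linearly stable with respect to every $n\ne m$ has Lebesgue density one at $E=0$.
\end{theorem}

Theorem \ref{main} concerns most data and does not assert orbital stability. It does not cover $P\ge m^2$.

\section{The Hill equations and the twist}

In this section $n,a,b\ne m$. On functions of $\ph_0$ a dot means $\omega\partial_{\ph_0}$, and $\av{\cdot}$ is the mean over all angles.

\subsection{Floquet data}
Let $\mathsf M_n$ be the monodromy matrix of \eqref{hill} from $\ph_0$ to $\ph_0+2\pi$, and let $\Delta_n(I)$ be its trace. Both are holomorphic near $I\in[0,\infty)$. If $I$ is real and $|\Delta_n|<2$, there is a periodic $f_n>0$ such that $\sqrt{f_n}\exp(\pm i\int dt/f_n)$ solve \eqref{hill}. We put $\Omega_n=2\av{1/f_n}$, so that $\Delta_n=2\cos(\pi\Omega_n/\omega)$.

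Multiply the traceless part of $\mathsf M_n$ on the right by $\left(\begin{smallmatrix}0&1\\-1&0\end{smallmatrix}\right)$. The result is symmetric, and it is a periodic solution of the linear equation satisfied by $(\xi,\dot\xi)^T(\xi,\dot\xi)$. If $\mathsf M_n\ne\pm\mathrm{Id}$, all symmetric periodic solutions are proportional to it. Let $\Gamma_n$ be its multiple whose upper left entry has mean $n^{-2}$.

\begin{lemma}\label{low}
{\rm(i)} $\Gamma_n$ is meromorphic in $I$ and tends to $n^{-2}\mathrm{diag}(1,\lambda_n^2)$ as $I\to0$.

{\rm(ii)} If $P<n^2$, then $|\Delta_n|<2$ for small $I>0$, and $\Omega_n=2\lambda_n+2e_ne_mI+o(I)$.

{\rm(iii)} Outside a countable set of loads disjoint from $[0,\frac12]$, none of the functions $\Delta_a$, $\Delta_a^2-4$, $\Delta_a^2-\Delta_b^2$ $(a\ne b)$ vanishes identically in $I$.
\end{lemma}

\begin{proof}
At $I=0$ the equation has constant coefficients. If $\mathsf M_n(0)\ne\pm\mathrm{Id}$, then (i) and (ii) follow from continuity and first order perturbation theory. Otherwise $\lambda_n=k\lambda_m$ with an integer $k\ge2$, and $n>m$. In the variable $\ph_0$, the first variation of $\mathsf M_n$ involves only the harmonics $0,\pm k$ of the first variation of the coefficient. By \eqref{small} the latter has only the harmonics $0,\pm1$. Its mean is a nonzero multiple of $2(m^2-P)-3(n^2-P)<0$. To first order, $\mathsf M_n$ is therefore the monodromy of a constant coefficient equation with a nonzero frequency shift. This gives (i) and (ii) again.

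We have $\Delta_n(0)=2\cos(\pi\lambda_n/\lambda_m)$, and the functions $P\mapsto\lambda_n$ are linearly independent because their branch points differ. So (iii) holds, already at $I=0$, for all but countably many $P$.

Let now $0\le P\le\frac12$. Then $e_n\in[1,\sqrt2]$ is nonincreasing in $n$. By (ii), a failure of (iii) would give $\Omega_a\pm\Omega_b=k\omega$ along a sequence $I\to0$, with $a\ge b$ and $k\ge1$. Hence
\[
\lambda_a\pm\lambda_b=k\lambda_m,\qquad e_a\pm e_b=\tfrac32ke_m .
\]
With the minus sign this contradicts $e_a\le e_b$. With the plus sign and $k\ge2$ it contradicts $2\sqrt2<3$. With the plus sign and $k=1$ we get $a,b<m$, so $e_a+e_b\ge2e_m$, again a contradiction.
\end{proof}

\begin{lemma}\label{high}
Fix $\bar I>0$. There are an open rectangle $\mathcal U\supset[0,\bar I]$ in $\C$, an integer $n_0$, and holomorphic functions $r_n=2n^2/\omega+O(1)$ on $\mathcal U$, real on the real axis, with the following property. If $n\ge n_0$, $I\in\mathcal U\setminus\{0\}$ and
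\begin{equation}\label{away}
\dist(r_n(I),\Z)\ge|I|n^{-2},
\end{equation}
then there is a periodic $f_n$, holomorphic in $I$, such that $\sqrt{f_n}\exp(\pm i\int dt/f_n)$ solve \eqref{hill} and
\begin{equation}\label{fn}
1/f_n=n^2+\tfrac12(\Xi-P)+O(n^{-2}),\qquad\Omega_n/\omega=r_n+O(e^{-cn}),
\end{equation}
uniformly on a fixed complex strip in $\ph_0$. For real $I$, $f_n$ is positive.
\end{lemma}

\begin{proof}
The function $\exp\int(in^2+v)\,dt$ solves \eqref{hill} if
\[
\dot v+2in^2v+v^2+n^2(\Xi-P)=0 .
\]
We work in the Wiener algebra of a strip, which we shrink finitely many times. First project the equation on the harmonics $|l|\le n$. There the inverse of $\omega\partial_{\ph_0}+2in^2$ has norm at most $n^{-2}$, so a contraction gives a solution $v^0=\frac i2(\Xi-P)+O(n^{-2})$. Its residual in the full equation is $O(e^{-cn})$. By \eqref{small} the residual vanishes to second order at $I=0$, so it is $O(|I|^2e^{-cn})$.

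Put $r_n=2(n^2-i\av{v^0})/\omega$. It is real for real $I$ because $\Xi$ is even. Conjugating by the exponential of a primitive of $2(v^0-\av{v^0})$, we see that $\omega\partial_{\ph_0}+2in^2+2v^0$ has an inverse of norm at most $C/\dist(r_n,\Z)$. Under \eqref{away}, a second contraction gives an exact solution $v=v^0+O(n^2e^{-cn})$. With $w=in^2+v$, the function $-w(-\ph_0)$ solves the same Riccati equation as $w$. We take $1/f_n=(w(\ph_0)+w(-\ph_0))/2i$.
\end{proof}

Since $\omega'>0$, we may take $\mathcal U$ so thin that, for $n\ge n_0$,
\begin{equation}\label{rn}
cn^2\le|r_n'|\le Cn^2,\qquad|\im r_n(I)|\ge cn^2|\im I| .
\end{equation}
By the Borel--Cantelli lemma, almost every real $I$ satisfies
\begin{equation}\label{BC}
\dist(r_n(I),\Z)\ge n^{-3/2}\quad\text{for all large }n .
\end{equation}

\subsection{Coordinates around the mode}
Assume \eqref{BC} and $|\Delta_n(I)|<2$ for all $n$. Define $\psi_n$, of mean zero, by $\dot\psi_n=2/f_n-\Omega_n$. Put $\beta_n=2n^2\av{f_n}=2+O(n^{-2})$, $\beta_0=1$, $\Omega_0=\omega$, and
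\[
q_n=2\sqrt{\tfrac{f_nJ_n}{\beta_n}}\cos\tfrac{\ph_n+\psi_n}2,\qquad
\dot q_n=\tfrac{\dot f_n}{2f_n}\,q_n-2\sqrt{\tfrac{J_n}{\beta_nf_n}}\sin\tfrac{\ph_n+\psi_n}2 .
\]
This is the Floquet transformation of \eqref{hill}. To make it canonical in all variables, write the action of the $m$-th mode as $I+Y$, where
\[
Y=J_0+\sum_nY_n,\qquad\omega Y_n=\Omega_nJ_n/\beta_n-H_n,\qquad H_n=\tfrac12\big(\dot q_n^2+(\lambda_n^2+n^2\Xi)q_n^2\big).
\]
The Poisson bracket becomes $\{f,g\}=\sum_{n\ge0}\beta_n(f_{\ph_n}g_{J_n}-f_{J_n}g_{\ph_n})$. Put $S_n=n^2q_n^2$ and $S=\sum_{n\ne m}S_n$. Dropping the constant $E$, we have $H=\Lambda+W$ with $\Lambda=\sum_{n\ge0}\Omega_nJ_n/\beta_n$ and
\begin{equation}\label{W}
W=h(I+Y)-h(I)-\omega Y+\tfrac12\big(\Xi(I+Y,\ph_0)-\Xi(I,\ph_0)\big)S+\tfrac14S^2 .
\end{equation}

Let $X_n^\pm=J_ne^{\pm i\ph_n}$. Define $\psi$, of mean zero, by $\dot\psi=\Xi-\av\Xi$, and put $y=-\dot\psi/2\omega$. From \eqref{fn} we get $\Omega_n=2n^2+O(1)$ and
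\begin{equation}\label{SY}
S_n=J_n+\tfrac12(e^{i\psi}X_n^++e^{-i\psi}X_n^-)+O(n^{-2}),\qquad Y_n=yJ_n+O(n^{-2}).
\end{equation}
Here $O(n^{-2})$ is a linear combination of $J_n,X_n^\pm$ whose coefficients are bounded by $Cn^{-2}$ on a fixed strip in $\ph_0$. Also
\begin{equation}\label{En}
|\Omega_nJ_n/\beta_n-\E_n|\le Cn^{-2}\E_n,\qquad C^{-1}n^2J_n\le\E_n\le Cn^2J_n .
\end{equation}

The quadratic part of $W$ is $W_2=\frac12h''Y^2+\frac12\Xi_IYS+\frac14S^2$. The \emph{twist} is the quadratic form $\Q(J)=\av{W_2}$. For a vector $v$ we write
\[
A(v)=\sum_{n\ge1}v_n,\qquad|v|_*=\max\big\{\sup_{n\ge0}|v_n|,\,|A(v)|\big\},
\]
and we abbreviate $A=A(J)$. For $k$ with integer entries, $|k|=\sum|k_n|$.

\begin{proposition}\label{twist}
Let $P$ be as in Lemma \ref{low}{\rm(iii)}. For almost every $I$ such that $|\Delta_n(I)|<2$ for all $n$, there are $c,M_0>0$ with the following properties.

{\rm(i)} If $k\ne0$ is supported in $[0,N]$ and $\sum_{n\ge1}|k_n|\le2$, then $|k\cdot\Omega|\ge cN^{-5}$.

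{\rm(ii)} If $N\ge M_0$ and $v$ is supported in $[0,N]$, then $\max_{n\le N}|\partial_{J_n}\partial_v\Q|\ge c|v|_*$.
\end{proposition}

\begin{proof}
(i) We must keep $\Omega_a/\omega$ and the nontrivial combinations $(\Omega_a\pm\Omega_b)/\omega$, $a\ge b$, away from $\Z$. By Lemma \ref{low}(iii), none of them is an integer, for almost every $I$.

By countable exhaustion, we may assume that \eqref{BC} holds for $n\ge n_1$, and that $I$ lies in a compact interval where $|\Delta_n|<2$ for $n<n_1$. For fixed $n\ge n_1$, the inequality in \eqref{BC} defines $O(n^2)$ intervals. On them, \eqref{fn} and the Cauchy estimate on discs of radius $n^{-4}$ give $(\Omega_n/\omega)'=2n^2(1/\omega)'+O(1)$. Thus, for large $a$, each of our functions has derivative of modulus between $1$ and $Ca^2$ on $O(a^2)$ intervals. It is within $a^{-5}$ of $\Z$ on a set of measure $O(a^{-3})$. This is summable over $b\le a$, and Borel--Cantelli proves (i).

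(ii) In $Y$ and $S$, the terms $yJ_n$ and $J_n$ displayed in \eqref{SY} add up to $yA$ and $A$. Regard this $A$ as an independent variable, and let $\hat Q$ be the resulting Hessian of $\Q$ in $(J_0,A,(J_n))$. Assign the size $1$ to the indices $0$ and $A$. Then \eqref{SY} gives
\begin{equation}\label{entries}
\hat Q_{ab}=\tfrac14\delta_{ab}\big(1+O(a^{-2})\big)+O(a^{-2}b^{-2}).
\end{equation}
We claim that $\hat Q$ is invertible on $\ell^\infty$ for almost every $I$.

Since $\av{Y_n}=O(n^{-2})J_n$, a shift of $J_0$ replaces $Y_n$ by $(\av{H_n}-H_n)/\omega$ without affecting invertibility or \eqref{entries}. After this shift the entries involve the modes only through the matrices $\Gamma_n$. Indeed, consider quadratic forms in $(q_n,\dot q_n)$ with matrices $\mathsf A,\mathsf B$. Their $\ph_n$-averages, and that of their product, are
\[
J_n\tr\mathsf A\Gamma_n,\qquad J_n\tr\mathsf B\Gamma_n,\qquad
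J_n^2\big(\tfrac12\tr\mathsf A\Gamma_n\,\tr\mathsf B\Gamma_n+\tr\mathsf A\Gamma_n\mathsf B\Gamma_n\big).
\]
So each entry is meromorphic on $\mathcal U$. By Lemma \ref{high}, the bounds behind \eqref{entries} hold also for complex $I$, for all the modes that satisfy \eqref{away}.

Let $\mathcal D(I)=\det(4\hat Q)$; see Proposition \ref{classical}. By \eqref{rn}, on a compact subset of $\mathcal U\cap\{\im I>0\}$ condition \eqref{away} holds for all large $n$. Hence $\mathcal D$ is meromorphic in this half rectangle.

Let $x$ be real, satisfy \eqref{BC}, and be a pole of no $\Gamma_n$. In a Stolz angle at $x$, \eqref{rn} gives $\dist(r_n(I),\Z)\ge c\dist(r_n(x),\Z)$. So \eqref{entries} is uniform near the vertex, and $\mathcal D$ has the nontangential limit $\mathcal D(x)$.

Finally, let $I\to0$ along the positive imaginary axis. There \eqref{away} holds for all large $n$, uniformly. By Lemma \ref{low}(i) and \eqref{small}, the form converges entrywise to
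\[
\tfrac32e_m^2J_0^2+e_mJ_0A+\tfrac14A^2+\tfrac18\sum J_n^2 ,
\]
whose determinant is not zero. By dominated convergence $\mathcal D\not\equiv0$. The Luzin--Privalov theorem now gives $\mathcal D(x)\ne0$ almost everywhere, and the claim follows.

Let $v$ be as in (ii), let $w=\hat Q(v_0,A(v),(v_n))$, and let $\mathfrak m$ be the maximum in (ii). Then $|w_0|\le\mathfrak m$, and $|w_n+w_A|\le\mathfrak m$ for $1\le n\le N$.Moreover $w_n=\frac14v_n+O(n^{-2})|v|_*$ for all $n\ge1$. Summing over $n\le N$ gives $|w_A|\le2\mathfrak m+C|v|_*/N$. Therefore
\[
|v|_*\le C\|w\|_\infty\le C\mathfrak m+C|v|_*/N,
\]
which proves (ii) for large $N$.
\end{proof}

\section{Proof of Theorem \ref{density} and of Theorem \ref{main}(ii)}

Let $P<1$ and fix $n_1\ge n_0$. By Lemma \ref{low}(ii), stability holds with respect to all $n<n_1$ if $I>0$ is small. By Lemma \ref{high}, it holds with respect to $n\ge n_1$ under \eqref{away}. By \eqref{rn}, the set of $I\in(0,x)$ where \eqref{away} fails has measure at most $C(n^2x+1)xn^{-4}$. Summing over $n\ge n_1$, the unstable set has upper density at most $Cn_1^{-3}$ at $0$. Since $n_1$ is arbitrary, Theorem \ref{density} follows.

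By Lemma \ref{low}(iii), for almost every $E$ no $\Delta_n$ equals $\pm2$. Thus in case (i) of Theorem \ref{main} all $|\Delta_n|<2$, while in case (ii) some $|\Delta_n|>2$. In the latter case there are linear coordinates $x_\pm$ for $(q_n,\dot q_n)$, periodic in $\ph_0$, in which \eqref{hill} reads $\dot x_\pm=\pm\lambda x_\pm$ with $\lambda>0$. Within distance $r$ of $\mathcal O_E$, both $\dot\ph_0$ and the coefficient in the equation for $q_n$ change by $O(r)$. For small $r$, the function $\mathcal V=x_+^2-x_-^2$ therefore satisfies
\[
\dot{\mathcal V}\ge\lambda(x_+^2+x_-^2)\ge\lambda|\mathcal V| .
\]
If $\mathcal V$ is bounded on $\R$, then $\mathcal V\equiv0$, and so $x_\pm\equiv0$. This has probability zero when $M\ge n$. \qed

\section{A normal form around the mode}\label{s:nf}

From now on $I$ is as in Proposition \ref{twist}. Only the modes $n\le M$ are present, with $M_0\le M<\infty$. Unless stated otherwise, no constant depends on $M$.

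\subsection{Norms}
Put $\nu(k)=\sum_{n\ge1}k_nn^2$. For $f=\sum f_k(J)e^{ik\cdot\ph}$, a domain $D$ of complex actions, and $0<p\le1$, define
\[
\|f\|_{p,D,s}^p=\sum_k\big(e^{s|k|}\sup_D|f_k|\big)^p,\qquad
[f]_{p,D,s}^p=\sup_{\nu\in\Z}\sum_{\nu(k)=\nu}\big(e^{s|k|}\sup_D|f_k|\big)^p .
\]
These $p$-th powers are subadditive, and $\|fg\|\le\|f\|\|g\|$, $[fg]\le[f]\|g\|$. We say that $f$ has \emph{level} $N$ if it does not depend on $\ph_n$ for $n>N$. Let $\mathbb B(r)$ be the ball $|v|_*<r$, and $\mathbb B^N(r)$ the set of its vectors supported in $[0,N]$. Lemma \ref{lie} in the Appendix estimates Lie series in these norms.

All our Hamiltonians are real for real arguments. They also satisfy $f_k=0$ on $\{J_n=0\}$ whenever $n\ge1$ and $k_n\ne0$. This property survives brackets, selection of harmonics and division by functions of $J$. Hence all our transformations preserve the physical region $\{J_n>0\ \forall n\ge1\}$.

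Set $\mu=1/300$. We choose a small absolute constant $\tau\le\mu$, and afterwards a small $\eps$. Put
\begin{gather*}
1/p=2+\tau,\qquad\rho_0=\eps,\qquad\rho_n=\eps n^{-2+\tau},\\
\B_N(t)=\big\{J:\ |J_n|<t\rho_{\min(n,N)}\ \ \forall n\ge0,\quad|A|<2t\eps\big\}.
\end{gather*}
Levels will be powers of two. Let $N_*$ be the least one above $\eps^{-1/30}$, and $\bar M$ the least one that is at least $M$ and $N_*$.

\begin{proposition}\label{nf}
There are $s_*>0$ and a symplectic map $\Psi=\Psi_{\bar M}\circ\dots\circ\Psi_{2N_*}\circ\Psi_{N_*}$ such that
\[
H\circ\Psi=h_0+\sum_{N_*\le N\le\bar M}R_N,\qquad h_0=\Lambda+\Q+\sum_{n>N_*}O(n^{-2})J_n^2 ,
\]
where the coefficients $O(n^{-2})$ are constants, $R_N$ has level $N$, and
\begin{equation}\label{RN}
[R_N]_{p,\B_N(3),2s_*}\le(\eps N^{-2})^{2+1/60}.
\end{equation}
The map $\Psi_N$ is generated by a Hamiltonian of level $N$. At real points it moves $J_n$ by at most $C\rho_nN^{-1/2}$ and each angle by at most $CN^{-1/2}$. Composition with $\Psi_N\circ\dots\circ\Psi_{N_*}$ is bounded from $\|\cdot\|_{1,\B_N(5),5s_*}$ to $\|\cdot\|_{1,\B_N(3),2s_*}$, uniformly in $N$.
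\end{proposition}

\subsection{Proof of Proposition \ref{nf}}
Let $W^N$ and $W_S^N$ be $W$ and $\partial_SW$ with all $X_n^\pm$, $n>N$, set to zero. Define
\[
H_N=\Lambda+W^N-B_N(W_S^N)^2+\frac18\sum_{n>N}J_n^2,\qquad B_N=\sum_{n>N}\frac{J_n}{2n^2}.
\]
Then $H_{\bar M}=H$. In Steps 1--4 we pass from $H_N$ to $H_{N/2}$ for $N>N_*$. In those steps the domains are taken with a fixed small radius $\eps_*$ in place of $\eps$; smallness comes from $N_*$ being large. We write $x\lesssim y$ for $x\le CN^{C_0\tau}y$, where $C_0$ is an absolute constant.

\smallskip\noindent\emph{Step 1: majorants.}
Treat the \emph{letters} $J_0,A,J_n,X_n^\pm$ as independent variables. For $\iota=\pm1$, their nonzero brackets are
\[
\{A,X_n^\iota\}=\{J_n,X_n^\iota\}=-i\iota\beta_nX_n^\iota,\qquad\{X_n^{-\iota},X_n^\iota\}=-2i\iota\beta_nJ_n ,
\]
and $\{\ph_0,J_0\}=1$. For series in the letters and $e^{\pm i\ph_0}$, write $f\preceq g$ for coefficientwise domination. Put
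\[
G=\sum_{1\le n\le N}(J_n+X_n^++X_n^-),\qquad G'=J_0+A+\sum_{n\ge1}\frac{J_n}{n^2}+\sum_{1\le n\le N}\frac{X_n^++X_n^-}{n^2}.
\]
The symbol $\G$ denotes any series
\[
C(1+G)^{d_0}(1-CG')^{-1}\sum_le^{-s|l|}e^{il\ph_0},
\]
with $d_0$ bounded by an absolute constant and $C,s>0$ independent of $N$. By \eqref{W} and \eqref{SY}, $W^N\preceq\G$. The symbol $\G$ will change only finitely many times. We can therefore fix $\eps_*,s_*$ so that all these series converge on $\B_N(6)$ and on the strip of width $6s_*$. In the norm of a majorant, each letter is replaced by its radius times its harmonic.

Call a mode $n$ \emph{top} if $N'<n\le N$, where $N'=N^{1-\tau}$. The \emph{block} is $N/2<n\le N$. Put $U=\sum_{\rm top}(X_n^++X_n^-)$ and $Z=\sum_{\rm top}J_n$.

In Steps 1--3 we use the exponent $p_1$ given by $1/p_1=2-2\tau$. Since $\sum\rho_n^{p_1}<\infty$, we have $\|\G\|\le C$. Clearly $[U]\lesssim N^{-2}$ and $\|Z\|\lesssim N^{-1}$. By the divisor bound, $\pm a^2\pm b^2=\nu\ne0$ has $\lesssim1$ solutions with $a,b\le N$. So the part of $U^2$ with $k\ne0$ has $[\cdot]\lesssim N^{-4}$. The part with $k=0$ has size $\lesssim N^{-3}$. Hence
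\begin{equation}\label{UZ}
[U(U+Z)]\lesssim N^{-3},\qquad[(U+Z)^d]\lesssim N^{-d}\quad(d\le3).
\end{equation}

Say that $f$ has \emph{type} $(e,d)$ if $f\preceq N^{-e+C_0\tau}(U+Z)^d\G$. A bracket merges at most two top letters into one. So bracketing with a function $\preceq\G$ preserves the type. Likewise, the bracket of types $(e,d)$ and $(e',d')$, with $d,d'\ge1$, has type $(e+e',d+d'-1)$.

Call $f$ \emph{negligible} if $[f]\lesssim N^{-5}$, and write $\equiv$ for equality up to negligible terms. By \eqref{UZ}, the types $(4,1)$, $(3,2)$, $(2,3)$ are negligible, and so is anything $\preceq N^{-2+C_0\tau}U(U+Z)\G$. Note also that $|B_N|\lesssim N^{-3}$ on $\B_N(6)$, and that $B_N$ commutes with every function of level $N$.

\smallskip\noindent\emph{Step 2: the generator.}
For $a$ in the block, let $W_a^\iota$ be $\partial W^N/\partial X_a^\iota$ with all top letters $X$ set to zero. By \eqref{SY},
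\begin{equation}\label{Wa}
W_a^\iota-\tfrac12e^{i\iota\psi}W_S^{N'}\preceq N^{-2}\G .
\end{equation}
Put $V_1=\sum_{a,\iota}X_a^\iota W_a^\iota$. Let $V_2$ be the sum of the monomials $X_a^\iota X_b^{\iota'}$ of $\frac14S^2$ with $a$ in the block, $b$ top and $(a,\iota)\ne(b,-\iota')$. The omitted diagonal monomials sum to $\frac18\sum_{\rm block}J_a^2$, up to a negligible term. Any other monomial of $W^N-W^{N/2}$ contains two top letters $X$, and at least one of them comes from $Y$, with a factor $O(N'^{-2})$. Thus, with $V=V_1+V_2$,
\begin{equation}\label{diff}
W^N-W^{N/2}\equiv V+\tfrac18\sum_{\rm block}J_a^2 .
\end{equation}

Obtain $\chi_i$ from $V_i$ by keeping the monomials with $|k|\le N^\tau$ and dividing each by $ik\cdot\Omega$. Then $\{\Lambda,\chi_i\}=-V_i$, up to a term of type $(4,1)$. Indeed, the discarded monomials have a high degree or a high harmonic in $\ph_0$, and so gain $e^{-cN^\tau}$ at the cost of changing $\G$. The divisors are at least $cN^2$ in $\chi_1$, and at least $cN(1+|a-b|)$ in $\chi_2$. So $\chi_1$ has type $(2,1)$ and $\chi_2$ has type $(1,2)$.

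Put $\widetilde W=W^N-\frac12V$. A bracket with $\widetilde W$ either keeps a letter $X_a^\iota$ or turns it into $J_a$. Hence
\[
\{\widetilde W,\chi_2\}\preceq\G\sum_{\substack{a,b\ {\rm top}\\(a,\iota)\ne(b,-\iota')}}\frac{(X_a^\iota+J_a)X_b^{\iota'}}{N(1+|a-b|)}\equiv0 .
\]
For the terms $XX$ we used the divisor bound. For the terms $JX$ we summed over $a$ first.

Every monomial of $\{\widetilde W,\chi_1\}\preceq N^{-2}\G$ contains a block letter. Those with a top $X$ and a second top letter are negligible. Let $V_3$ be the sum of those whose only top letter is a block letter $X$. Define $\chi_3$ from $V_3$ as above; it has type $(4,1)$.

There remain the monomials without any top $X$. Write $\chi_1=\sum X_a^\iota\hat W_a^\iota$. Their sum is exactly
\[
\tfrac12\sum_{a,\iota}(-2i\iota\beta_aJ_a)\,W_a^{-\iota}\hat W_a^\iota .
\]
Comparing the divisors with $\iota\Omega_a$, we find
\[
\hat W_a^\iota-\frac{W_a^\iota}{i\iota\Omega_a}\preceq N^{-4}\Big(1+\sum_{b\le N'}b^2(X_b^++X_b^-)\Big)\G .
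\]
The term in parentheses has $[\cdot]\lesssim1$, and $\|Z\|\lesssim N^{-1}$, so this error is negligible. By \eqref{Wa}, the sum is therefore $\equiv-(B_{N/2}-B_N)(W_S^{N'})^2$. Replacing $N'$ by $N/2$ costs $N^{-2}ZU\G\equiv0$. We conclude that
\begin{equation}\label{second}
\{\widetilde W,\chi_1+\chi_2\}\equiv V_3-(B_{N/2}-B_N)(W_S^{N/2})^2 .
\end{equation}

\smallskip\noindent\emph{Step 3: the remainder for $p_1$.}
Let $\Psi_N$ be the time-one map of $\chi=\chi_1+\chi_2+\chi_3$. For $a$ in the block,
\[
\sum_{b\le N}\Big(\frac{\rho_b}{N(1+|a-b|)}\Big)^{p_1}\le CN^{-2p_1},
\]
as one sees by separating $b\le N/4$ from $b>N/4$. Consequently
\[
\|\chi\|_{p_1}\le CN^{1/p_1-2}\rho_N=CN^{-2\tau}\rho_N .
\]
Lemma \ref{lie} applies with $r=N^{-\tau/2}\rho_N$, $\sigma=N^{-\tau/2}s_*$ and $\eta\le CN^{-\tau}$. The losses of domain, and the numbers $\eta^{p_1}$, have small sums over the levels $N>N_*$.

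Write $\ad=\{\cdot,\chi\}$. The rules for types give
\[
\ad H_N\equiv-V-V_3+\{W^N,\chi_1+\chi_2\},\quad\ad^2H_N\equiv-\{V,\chi_1+\chi_2\},\quad\ad^3H_N\equiv0 .
\]
By Lemma \ref{lie}, the rest of the Lie series is negligible too. Moreover $B_N\big((W_S^N)^2-(W_S^{N/2})^2\big)\preceq B_NU\G\equiv0$. Together with \eqref{diff} and \eqref{second}, this gives $H_N\circ\Psi_N\equiv H_{N/2}$. Put
\[
\hat R_N=(H_N\circ\Psi_N-H_{N/2})\circ\Psi_{N/2}\circ\dots\circ\Psi_{2N_*}.
\]
For $L\le N$ we have $\B_N(t)+\mathbb B^L(\sigma\rho_L)\subset\B_N(t+\sigma)$. So Lemma \ref{lie} also controls these compositions, and
\begin{equation}\label{fine}
[\hat R_N]_{p_1,\B_N(4),4s_*}\lesssim N^{-5}.
\end{equation}

\smallskip\noindent\emph{Step 4: crossing the exponent $1/2$.}
Fix a small absolute $\zeta>0$ and assume $\tau\le\zeta$. Expand $f$ in powers of $J_0,A,J_n$ and in the harmonics $e^{ik\cdot\ph}$. Let $\tn f_t$ be the sum of the moduli of the coefficients, weighted by the radii of $\B_N(t)$ and by
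\[
e^{ts_*|k|}\prod_{n\ge1}n^{(1+\zeta)|k_n|}.
\]
This is a Banach algebra norm. We have $\tn{G'}\le C\eps_*$ and $\tn G\le CN^{2\zeta}$. For small $\zeta$, therefore, $\tn\G\le CN^{1/10}$.

The bounds on the divisors give $\tn{\partial_x\chi}\le CN^{-1.8}$ for every letter $x$. They also show that $\partial_{\ph_0}\chi$ and $\{A,\chi\}$ have norm at most $CN^{-1.7}$. Applied to a letter of mode $n\le N$, the operators $\partial_{J_n}$ and $\rho_n^{-1}\partial_{\ph_n}$ produce a norm at most $CN^{1+\zeta}$. So every component of the vector field of $\chi$ has norm at most $CN^{-1/2}$, provided the action components are divided by their radii. This proves the stated bounds on the displacements; by homogeneity they persist for $\eps\le\eps_*$.

Termwise differentiation now gives $\tn{\{f,\chi\}}_t\le C\sigma^{-1}N^{-1/2}\tn f_{t+\sigma}$, also when $f$ has a higher level. As in Lemma \ref{lie}, the Lie series converge in this norm, and the successive compositions are uniformly bounded. Since $H_N-H_{N/2}$ and $\ad H_N$ are $\preceq\G$, we obtain $\tn{\hat R_N}_4\le CN$.

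Let $1/p_0=2+\zeta/2$ and $\varsigma=1/(1+\zeta/2)$. The series
\[
\sum_k\Big(e^{s_*|k|}\prod_{n\ge1}n^{(1+\zeta)|k_n|}\Big)^{-\varsigma}
\]
is bounded independently of $M$, because $(1+\zeta)\varsigma>1$. H\"older's inequality gives $\|\hat R_N\|_{p_0,\B_N(4),3s_*}\le CN$. We interpolate this with \eqref{fine} to reach the exponent $p$. The weight of $p_0$ in the interpolation is at most $6\tau/\zeta$. We now fix $\tau$ so small that the resulting bound is $CN^{-4.9}$.

All coefficients of $\hat R_N$ vanish to second order at $J=0$. Returning to the radius $\eps$, the Schwarz lemma gives
\begin{equation}\label{49}
[\hat R_N]_{p,\B_N(4),3s_*}\le C\eps^2N^{-4.9}.
\end{equation}

\smallskip\noindent\emph{Step 5: the lowest level.}
Let $W_2^{N_*}$ be the quadratic part of $W^{N_*}$. Solve $\{\Lambda,\chi\}=\av{W_2^{N_*}}-W_2^{N_*}$, and let $\Psi_{N_*}$ be the time-one map of $\chi$. By Proposition \ref{twist}(i), $\|\chi\|_p\le C\eps^2N_*^6$. Lemma \ref{lie} applies with $r=\rho_{N_*}$, $\sigma=s_*$ and $\eta\le C\eps N_*^8$. Hence $H_{N_*}\circ\Psi_{N_*}=h_0+R_{N_*}$, where
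\[
h_0=\Lambda+\av{W_2^{N_*}}+\tfrac18\sum_{n>N_*}J_n^2,\qquad\|R_{N_*}\|_p\le C\eps^3N_*^9 .
\]
By \eqref{SY}, $h_0$ has the stated form. For $N>N_*$ put $R_N=\hat R_N\circ\Psi_{N_*}$. The last bound and \eqref{49} imply \eqref{RN}, because $N_*$ is of order $\eps^{-1/30}$. The assertion about $\|\cdot\|_1$ follows from Lemma \ref{lie}. \qed

\section{The random iteration}

Choose $\eps$ by $T=\eps^{1+\mu/2}$. Let $\pi_M$ be the probability measure on the physical region with uniform angles and with density proportional to $e^{-\mathcal L/T}$, where
\[
\mathcal L=|J_0|+\sum_{n\ge1}\Omega_nJ_n/\beta_n .
\]
The box $\mathcal C=\{|J_n|<\rho_n\ \forall n\}$ satisfies $\pi_M(\mathcal C)\ge1-C\sum_{n\ge1}e^{-c\eps^{-\mu/2}n^\tau}=1-o(1)$. Here and below, $o(1)$ refers to $T\to0$ and is uniform in $M$. Let $(J^*,\ph^*)$ have the law $\pi_M$ conditioned on $\mathcal C$.

Put $\gamma=\tau/2$ and
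\begin{gather*}
\delta_0^{1-\mu}=\eps N_*^{-2},\qquad\delta_{j+1}=\delta_j^{1+\tau/20},\qquad\ell_j=\log(1/\delta_j),\qquad K_j=\ell_j^3,\\
\eta_j=\delta_j^{\tau/4},\qquad s_0=2s_*,\qquad s_{j+1}=s_j-2/\ell_j\ge s_* .
\end{gather*}
Let $N_j$ be the largest level $N\le\bar M$ with $\eps N^{-2}\ge\delta_j^{1-\mu}$.

At step $j$ we observe $A(J^*)$, and every $J_n^*$ with $\rho_n\ge\delta_j/4$. Each observation carries an independent error of density proportional to $\exp(-\ell_j^2|x|/\delta_j)$. Call the results $o_A^j,o_n^j$, and put $o_n^j=0$ for the other $n$. Define
\[
D_j(r)=\{J:\ |J_n-o_n^j|<r\ \ \forall n,\quad|A-o_A^j|<r\},\qquad D_j=D_j(\delta_j).
\]
There are at most $1/\delta_j$ observations. So the event $\mathcal N_j=\{J^*\in D_j(\delta_j/4)\}$ fails with probability at most $\delta_j$. On $\mathcal N_j\cap\mathcal N_{j+1}$ we have $D_{j+1}(5\delta_{j+1})\subset D_j(\delta_j/2)$.

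\begin{proposition}\label{kam}
There are decreasing events $\mathcal S_j\subset\mathcal N_j$ whose intersection has probability $1-o(1)$, with the following property. On $\mathcal S_j$ there are symplectic maps $\phi_0,\dots,\phi_{j-1}$, a function $h_j(J)$ and a function $F_j$ of level $N_j$, all determined by $o^0,\dots,o^j$. With $\Phi_j=\phi_0\circ\dots\circ\phi_{j-1}$, they satisfy
\begin{equation}\label{ind}
\Big(h_0+\sum_{N\le N_j}R_N\Big)\circ\Phi_j=h_j+F_j\ \text{ on }D_j,\qquad[F_j]_{p,D_j,s_j}\le\delta_j^{2+\gamma}.
\end{equation}
Moreover $h_{i+1}=h_i+\av{F_i}$. The map $\phi_i$ has a generator of level $N_i$, to which Lemma \ref{lie} applies on $D_{i+1}(3\delta_{i+1})$ with $r=\delta_{i+1}$, $\sigma=1/\ell_i$ and $\eta\le\eta_i$.
\end{proposition}

\begin{proof}
Start with $\mathcal S_0=\mathcal N_0$ and $F_0=R_{N_*}$. Assume the statement for $j$, and work on $\mathcal S_j\cap\mathcal N_{j+1}$. We drop the index $j$ from $\ell,K,F$.

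\smallskip\noindent\emph{Step 1: frequencies.}
Let $\varpi_n=\beta_n\partial_{J_n}h_j$. Then $k\cdot\varpi=\partial_{\beta k}h_j$, where $\beta k=(\beta_nk_n)$. The Cauchy estimates for the $\av{F_i}$, $i<j$, and the form of $h_0$ show that on $D_j$
\[
|\partial_v\partial_{v'}(h_j-\Lambda-\Q)|\le o(1)|v|_*|v'|_* .
\]
They also give
\begin{equation}\label{freq}
|\varpi_n-\Omega_n|\le C\eps,\qquad|k\cdot\varpi-2\nu(k)|\le C|k|,\qquad|\partial_v(k\cdot\varpi)|\le C|k||v|_* .
\end{equation}
By Proposition \ref{twist}(ii), for each $k\ne0$ of level $N_j$ there is an index $n(k)\le N_j$ such that
\begin{equation}\label{trans}
|\partial_{J_{n(k)}}(k\cdot\varpi)|\ge c\quad\text{on }D_j .
\end{equation}

\smallskip\noindent\emph{Step 2: elimination.}
Call a harmonic $k$ of $F$, with $0<|k|\le K$, \emph{nonresonant} if $|k\cdot\varpi|\ge\delta_{j+1}$ on all of $D_{j+1}(5\delta_{j+1})$. Otherwise call it \emph{resonant}. Write accordingly
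\[
F=\av F+F^{\rm nr}+F^{\rm res}+F^{>K},\qquad\chi=\sum_{k\ {\rm nonresonant}}\frac{F_k}{ik\cdot\varpi}\,e^{ik\cdot\ph}.
\]
By \eqref{freq}, the divisor is at least $|\nu(k)|$ when $|\nu(k)|>CK$. Also $|\nu(k)|\le KN_j^2$. Summing over $\nu$, we get
\[
\|\chi\|_p^p\le C\big(K\delta_{j+1}^{-p}+(KN_j^2)^{1-p}\big)[F]_p^p .
\]
Now $N_j^{2(1-p)/p}\le\delta_j^{-(1-\mu)(1+\tau)}\le\delta_j^{-1}$, so $\|\chi\|_p\le\ell^C\delta_j^{2+\gamma}/\delta_{j+1}$. Thus Lemma \ref{lie} applies with $\eta\le\ell^C\delta_j^{2+\gamma}/\delta_{j+1}^2\le\eta_j$. Let $\phi_j$ be the time-one map of $\chi$. Since $\{h_j,\chi\}=-F^{\rm nr}$, the identity in \eqref{ind} holds for $j+1$ with
\begin{equation}\label{new}
F_{j+1}=F^{\rm res}+F^{>K}+\sum_{l\ge1}\frac1{l!}\ad^l\Big(F-\frac{F^{\rm nr}}{l+1}\Big)+\sum_{N_j<N\le N_{j+1}}R_N\circ\Phi_{j+1}.
\end{equation}
The second term has norm at most $e^{-\ell^2}[F]$, and the third at most $C\eta_j[F]$.

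\smallskip\noindent\emph{Step 3: the new levels.}
We claim that for $N\le N_{j+1}$
\begin{equation}\label{comp}
[f\circ\Phi_{j+1}]_{p,D_{j+1},s_{j+1}}\le2[f]_{p,\B_N(3),2s_*},
\end{equation}
and that the same holds for $\|\cdot\|_1$. Put $D^{(j+1)}=D_{j+1}$ and $D^{(i)}=D^{(i+1)}+\mathbb B^{N_i}(\delta_{i+1})$. Then $D^{(i+1)}\subset D_{i+1}(3\delta_{i+1})$, so Lemma \ref{lie} applies to each $\phi_i$ in turn. On $D^{(0)}$ we have $|A-A(J^*)|\le C\delta_1$ and
\[
|J_n-J_n^*|\le2\delta_{j+1}+\sum_{i\le j:\,N_i\ge n}\delta_{i+1}\le\rho_{\min(n,N)} .
\]
So $D^{(0)}\subset\B_N(3)$. Since $\sum\eta_i^p=o(1)$, \eqref{comp} follows.

By \eqref{RN}, the last term of \eqref{new} has norm at most $C\delta_j^{(1-\mu)(2+1/60)}$. With our choice of exponents, each of the last three terms of \eqref{new} has norm at most $\delta_{j+1}^{2+\gamma}/100$.

\smallskip\noindent\emph{Step 4: the resonant terms.}
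Given $o^0,\dots,o^j$, the density of $J^*$ on $\mathcal C$ is proportional to $e^{-\mathcal L/T}$ times the densities of the errors. Fix all coordinates except $J_n^*$, where $n\le N_j$. This coordinate ranges over an interval of length at least $\rho_n\ge\delta_j$. The logarithm of its density has Lipschitz constant at most
\[
CN_j^2/T+2\sum_{i\le j}\ell_i^2/\delta_i\le C\ell^2/\delta_j .
\]
Its conditional density is therefore at most $C\ell^2/\delta_j$.

If $k$ is resonant, then \eqref{freq} gives $|\nu(k)|\le CK$ and $|k\cdot\varpi(J^*)|\le CK\delta_{j+1}$. By \eqref{trans} and the convexity of $D_j$, the second inequality confines $J^*_{n(k)}$ to an interval of length $CK\delta_{j+1}$. Both $F$ and $\varpi$ are determined by $o^0,\dots,o^j$. Summing over $k$, we obtain
\[
\mathbb E\big(\mathbf 1_{\mathcal S_j\cap\mathcal N_{j+1}}[F^{\rm res}]_{p,D_j,s_j}^p\big)\le\ell^C\,\frac{\delta_{j+1}}{\delta_j}\,\delta_j^{p(2+\gamma)} .
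\]
Let $\mathcal S_{j+1}$ be the part of $\mathcal S_j\cap\mathcal N_{j+1}$ where $[F^{\rm res}]\le\delta_{j+1}^{2+\gamma}/100$. By Markov's inequality, this discards a probability at most
\[
\ell^C(\delta_{j+1}/\delta_j)^{1-p(2+\gamma)} .
\]
Since $p(2+\gamma)<1$, the sum of these numbers over $j$ is $o(1)$. Finally, $4\cdot100^{-p}<1$, so \eqref{ind} holds for $j+1$ on $\mathcal S_{j+1}$.
\end{proof}

\section{Proof of Theorem \ref{main}(i)}

\noindent\emph{Step 1: invariant tori.}
Work on $\bigcap\mathcal S_j$. Let $f$ be one of the functions $J_n$, $e^{i\ph_n}$. By Proposition \ref{nf}, \eqref{comp} and Lemma \ref{lie}, for large $j$ the function $f\circ\Psi\circ\Phi_j$ is bounded on $D_j$ times a fixed strip. It changes by $O(\eta_j)$ when $j$ increases by one. The total displacement of each angle is $o(1)$, so the angles are determined modulo $4\pi$. Hence $\Psi\circ\Phi_j(J^*,\cdot)$ converges uniformly to a map $\mathsf U$. The frequencies $\varpi(J^*)$ converge to some $\varpi^*$, with $|\varpi_n^*-\Omega_n|\le C\eps$.

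For large $j$ we have $N_j=\bar M$, and so $H\circ\Psi\circ\Phi_j=h_j+F_j$. On a bounded time interval, the orbit of this Hamiltonian through $(J^*,\ph)$ differs from $(J^*,\ph+t\varpi(J^*))$ by $O(\delta_j^2)$ in the actions and $O(\delta_j)$ in the angles. The Lipschitz constants of $\Psi\circ\Phi_j$ are $O(1/\delta_j)$ and $O(1)$, respectively. In these estimates the constants may depend on $M$. Passing to the limit, $\mathsf U(\ph+t\varpi^*)$ is a solution.

The map $\phi_i$ moves $J_n$ only if $n\le N_i$, and then by at most $\delta_{i+1}$. Together with Proposition \ref{nf}, this gives on the torus
\begin{equation}\label{disp}
|J_n-J_n^*|\le C\big(\eps\max(n,1)^{-2}\big)^{1+\mu}.
\end{equation}
In particular $|J_n|\le2\rho_n$. Since $T=\eps^{1+\mu/2}$, \eqref{En} and \eqref{disp} imply \eqref{concl} for small $T$.

\smallskip\noindent\emph{Step 2: compactness.}
Fix $T$. Let $\K$ be the closure in $\X$ of the union of all these tori, over all finite $M$ and all outcomes. Regard each $\mathsf U$ as a map from $(\R/4\pi\Z)^{\mathbb N}$, with the product topology, to $\X$. We claim that these maps are equicontinuous.

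Since $|J_n|\le2\rho_n$ and $\sum\rho_n<\infty$, it suffices to consider one function $f$ as in Step 1. Let $L\ge\max(n,N_*)$ be a level; factors $\Psi_N$ with $N>\bar M$ are understood to be the identity. At real points, $f\circ\Psi$ is within $CL^{-1/2}$ of $f_L=f\circ\Psi_L\circ\dots\circ\Psi_{N_*}$. Take $j$ with $\eps L^{-2}\ge\delta_j^{1-\mu}$. By \eqref{comp} and Lemma \ref{lie}, $f\circ\mathsf U$ is within $C(L^{-1/2}+\eta_j)$ of $f_L\circ\Phi_j(J^*,\cdot)$. This function depends only on the angles of index at most $\delta_j^{-1/2}$, and it is uniformly Lipschitz. All these bounds are independent of $M$, which proves the claim.

Consider points on the tori converging to a point of $\K$. By the Arzel\`a--Ascoli theorem, along a subsequence the maps $\mathsf U$ converge uniformly, while the phases and frequencies converge coordinatewise. So the solution through the limit point has the form $\mathsf U(\ph+t\varpi^*)$, with $\mathsf U$ continuous on a compact group. Hence every solution starting in $\K$ is global, is almost periodic, and satisfies \eqref{concl}.

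\smallskip\noindent\emph{Step 3: the measure of the tori.}
Fix $M$, and take $j$ so large that $N_j=\bar M$. Write $z=(J^*,\ph^*)$ and $x=\Psi\circ\Phi_j(z)$. We show that for every measurable $g\ge0$
\begin{equation}\label{dom}
\mathbb E\big(g(x)\mathbf 1_{\mathcal S_j}\big)\le(1+o(1))\int g\,d\pi_M .
\end{equation}

Let $\mathsf p_i(o^i\mid z)$ be the density of the $i$-th observation given $z$. The left side of \eqref{dom} is the integral over $\mathcal S_j$ of $g(x)\prod_{i\le j}\mathsf p_i(o^i\mid z)$ against $\pi_M(dz)\,do/\pi_M(\mathcal C)$. For fixed observations, the map $z\mapsto x$ is injective and preserves volume. We use it as a change of variables.

We have $\Lambda(x)+O(\eps^2)=H(x)=(h_j+F_j)(z)=\Lambda(z)+O(\eps^2)$. Also $J_0$ moves by $O(\eps^{1+\mu})$. Hence $|\mathcal L(x)-\mathcal L(z)|=o(T)$, and the densities of $\pi_M$ at $x$ and at $z$ have ratio $1+o(1)$.

Put $z_i=(\Psi\circ\Phi_i)^{-1}(x)$. This point depends only on $x$ and $o^0,\dots,o^i$. By Lemma \ref{lie}, the actions of $z$ and $z_{i-1}$ differ by at most $2\eta_{i-1}\delta_i$ in $\ell^1$. The function $\log\mathsf p_i$ is $2\ell_i^2/\delta_i$-Lipschitz for this distance. Therefore
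\[
\mathsf p_i(o^i\mid z)\le e^{4\ell_i^2\eta_{i-1}}\,\mathsf p_i(o^i\mid z_{i-1})\qquad(i\ge1).
\]
In the same way $\mathsf p_0(o^0\mid z)\le(1+o(1))\mathsf p_0(o^0\mid z_0)$. The product of all these factors is $1+o(1)$. We now drop the restriction to $\mathcal S_j$, giving $z_i$ a fixed value where it is undefined. Integrating successively in $o^j,o^{j-1},\dots,o^0$, each integral equals one. This proves \eqref{dom}.

On $\bigcap\mathcal S_j$, the point $x$ converges to a point of $\K$ as $j\to\infty$. Apply \eqref{dom} to continuous functions decreasing to the indicator of $\K$. By Proposition \ref{kam}, we get $\pi_M(\K)\ge1-o(1)$.

\smallskip\noindent\emph{Step 4: conclusion.}
On the support of $\mathbb P_{T,M}$ we have $|J_0|\le CT+C\sum n^{-2}\E_n$. By \eqref{En} and $\Omega_n=2n^2+O(1)$, it follows that
\[
\log\frac{d\mathbb P_{T,M}}{d\pi_M}\le C+\frac CT\sum_{n\ne m}n^{-2}\E_n .
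\]
The right side has bounded expectation under $\mathbb P_{T,M}$, uniformly in $T$ and $M$. Hence, for every $L>0$,
\[
\mathbb P_{T,M}(\K^c)\le e^L\pi_M(\K^c)+C/L .
\]
Thus $\mathbb P_{T,M}(\K)\to1$ as $T\to0$, uniformly for finite $M\ge M_0$. As $M\to\infty$, $\mathbb P_{T,M}$ converges weakly in $\X$ to $\mathbb P_{T,\infty}$. Since $\K$ is closed,
\[
\mathbb P_{T,\infty}(\K)\ge\limsup_{M\to\infty}\mathbb P_{T,M}(\K).
\]
Together with Step 2, this completes the proof. \qed

\section{Appendix: Lie series and classical tools}

\begin{lemma}\label{lie}
Let $\frac13\le p\le1$ and $r,\sigma>0$. Let $\chi$ have level $N$ and put $\ad=\{\cdot,\chi\}$. There is a constant $C_1$, depending only on $\sup\beta_n$, with the following property. Suppose that
\[
\eta:=\frac{C_1}{r\sigma}\,\|\chi\|_{p,D+\mathbb B(2r),s+2\sigma}\le\frac12 .
\]
Then the time-one map $\phi$ of $\chi$ is defined on $D\times\{|\im\ph_n|<s\}$. It moves the actions by at most $\eta r$ in $\ell^1$, and each angle by at most $\eta\sigma$. Moreover $f\circ\phi=\sum_l\ad^lf/l!$, with
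\[
[\ad^lf/l!]_{p,D,s}\le\eta^l\,[f]_{p,D+\mathbb B^N(r),s+\sigma}.
\]
The same estimate holds for $\|\cdot\|_{p'}$ if $p\le p'\le1$.
\end{lemma}

\begin{proof}
The bounds on the flow are Cauchy estimates. For the series, write
\[
\{f,\chi\}=i\sum_{k,k'}\big(f_k\,\partial_{\beta k}\chi_{k'}-\chi_{k'}\,\partial_{\beta k'}f_k\big)e^{i(k+k')\cdot\ph}.
\]
Here $|\beta k|_*\le C|k|$, and $\beta k'$ is supported in $[0,N]$. For each of the $l$ brackets, give up $\mathbb B^N(r/l)$ in the domain of $f$ and $\sigma/l$ in its strip. The Cauchy estimate bounds each term by $Cl/(r\sigma)$ times the product of the weighted suprema of $f_k$ and $\chi_{k'}$. Raise to the power $p$ and sum, using that $\nu$ is additive. Each bracket then costs $Cl\|\chi\|_p/(r\sigma)$, and $l^l/l!\le e^l$. The series is the Taylor series in time of $f$ along the flow. The last assertion follows in the same way, since $\|\chi\|_{p'}\le\|\chi\|_p$.
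\end{proof}

We also used the following classical facts.

\begin{proposition}\label{classical}
{\rm(i)} (Luzin--Privalov; see \cite{CL}.) A function meromorphic in a rectangle, with nontangential limit zero on a subset of positive length of one side, vanishes identically.

{\rm(ii)} (von Koch; see \cite{GGK}.) If $\sum_{a,b}|\mathsf K_{ab}|<\infty$, the determinants of the finite sections of $\mathrm{Id}+\mathsf K$ converge. The limit is holomorphic in $\mathsf K$ for this norm. It is nonzero exactly when $\mathrm{Id}+\mathsf K$ is invertible on $\ell^\infty$.

{\rm(iii)} (Divisor bound.) For $\nu\ne0$ and every $\delta>0$, the equations $a^2\pm b^2=\nu$ have at most $C_\delta|\nu|^\delta$ integer solutions.
\end{proposition}

\end{document}
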